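\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{\mathbf l}
\newcommand{\bh}{\mathbf h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{Which Commutators Characterize Product $BMO$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about recognizing the product space $BMO$ of Chang and
R.~Fefferman \cite{CF} by commutators with translation invariant operators. In
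one parameter the Hilbert transform does this, by Nehari's theorem \cite{N}. We
exhibit a single Fourier multiplier that does it in every number of parameters.
We also show that no finite set of Calder\'on--Zygmund convolution operators can
do it, and we classify the smooth vector valued ones that can.

Let $H=\sgn(D)$ be the Hilbert transform. Throughout, $H^1$ is the $n$ parameter
Hardy space on $\R^n$, with norm
$\sum_{A\subset\{1,\dots,n\}}\|\prod_{i\in A}H_i\,h\|_1$, and $BMO$ is its dual.
Let $\mathcal D$ be the span of the tensor products of functions in
$C_c^\infty(\R)$. Let $\mathcal D_0$ be the span of those whose factors all have
mean zero; it is dense in $H^1$. For $b\in L^1_{\rm loc}$, the norm $\|b\|_{BMO}$
is the supremum of $|\int bh|$ over $h\in\mathcal D_0$ with $\|h\|_{H^1}\le1$.
Given multipliers $T_1,\dots,T_n$ on the line, put
\[
C_b(T_1,\dots,T_n)=[\cdots[[M_b,T_1],T_2],\dots,T_n],
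\]
where $M_bf=bf$ and $T_i$ acts in the variable $x_i$. For $f,g\in\mathcal D$ we
have $\int gC_bf=\int b\,B(f,g)$, where $B$ is the tensor product of the maps
$(f,g)\mapsto gT_if-fT_i^tg$. Since $B(f,g)\in\mathcal D_0$, this defines $C_b$
for every $b\in L^1_{\rm loc}$.

Ferguson and Sadosky \cite{FS} proved that
$\|C_b(H,H)\|_{2\to2}\lesssim\|b\|_{BMO}$. The reverse inequality is the main
theorem of Ferguson and Lacey \cite{FL}. Holmes, Treil and Volberg
\cite[\S10]{HTV} found that a step in its proof is false. The inequality itself
has now been disproved by Limani, Perfekt and Rydhe \cite{LPR} and by Ma, Lu and
Zu \cite{MLZ}; see \cite{DPV} for a dyadic shift. So an improvement of that
theorem must first correct it. The closest positive result is due to Blasco and
Pott \cite{BP}, who characterized dyadic product $BMO$ by a supremum over all
Haar multipliers. In another direction, $BMO$ can be recovered from a Schatten
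class hypothesis \cite{BaP}.

We show that one commutator is enough, once some signs in the symbol of $H$ are
changed. Fix a sequence of signs $\eps=(\eps_1,\eps_2,\dots)$ in which every
finite word of signs occurs. Almost every sequence has this property. Let
$H_\eps=m_\eps(D)$, where
\[
m_\eps(\xi)=\eps_{j-k}\sgn\xi\qquad\text{if }\
2^j+2^k\le|\xi|<2^j+2^{k+1},\quad k<j .
\]
Like $H$, this is a unitary involution with an odd symbol, and it commutes with
translations and dyadic dilations.

\begin{theorem}\label{t.one}
For $n\ge2$, $1<p<\infty$ and all $b\in L^1_{\rm loc}(\R^n)$,
\[
\|b\|_{BMO}\approx\|C_b(H,H_\eps,\dots,H_\eps)\|_{p\to p}
\approx\|C_b(H_\eps,\dots,H_\eps)\|_{p\to p}.
\]
\end{theorem}

In the plane, then, only one of the two Hilbert transforms has to be modified.
Duality gives a substitute for the weak factorization asserted in \cite{FL}. Put
$E=\{m_\eps=1\}$.

\begin{corollary}
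Every $h\in L^1(\R^2)$ with spectrum in $[0,\infty)^2$ is a sum $\sum f_jg_j$
with $\sum\|f_j\|_2\|g_j\|_2\lesssim\|h\|_1$. For each $j$, the transforms
$\widehat f_j$ and $\widehat g_j$ both vanish off $\R_+\times E$, or both vanish
off $\R_+\times(-E)$.
\end{corollary}

Indeed, by Theorem~\ref{t.one} and the Hahn--Banach theorem, $h$ is a sum of
terms $B(f,g)$, formed with $(H,H_\eps)$, with the stated control. Now
$B(f,g)=4\sum_{\sigma,\tau=\pm}\sigma\tau f_{\sigma\tau}g_{\sigma\tau}$, where
$f_{\sigma\tau}$ is the part of $f$ with frequencies in
$\sigma\R_+\times\tau E$. The terms with $\sigma=-$ add up to an integrable
function with spectrum in $\{\xi_1=0\}$, hence to zero.

Classical operators cannot take the place of $H_\eps$. A bounded symbol $m$ is of
\emph{H\"older type} if $|m(\xi)-m(\eta)|\le C(|\xi-\eta|/|\xi|)^\gamma$ for some
$\gamma>0$. This includes every Calder\'on--Zygmund convolution operator with a
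standard kernel. It is of \emph{Marcinkiewicz type} if its variations on the
intervals $\pm[2^j,2^{j+1}]$ are bounded.

\begin{theorem}\label{t.finite}
Let $\mathcal F$ be a finite set of multipliers on the line, each of H\"older or
Marcinkiewicz type. For every $d\ge1$ there is a finite sum of exponentials $b$
on $\R^2$ with
\[
\|b\|_{BMO}\ge\sqrt d/8,\qquad
\|C_b(T_1,T_2)\|_{2\to2}\le C_{\mathcal F}\quad(T_1,T_2\in\mathcal F).
\]
\end{theorem}

The Marcinkiewicz condition is sharp here. Theorem~\ref{t.one} also holds for
symbols whose variation on $[2^j,2^{j+1}]$ tends to infinity as slowly as we
please; see the remark after Lemma~\ref{l.eps}.

Infinite families can succeed, and we can say exactly when. A \emph{system} is a
finite or infinite sequence $u$ of smooth real functions on $\R\setminus\{0\}$,
each of them even or odd, such that $\|\xi^ru^{(r)}(\xi)\|_{\ell^2}$ is bounded
for every $r\ge0$. It defines an operator $u(D):L^2\to L^2(\ell^2)$. Call $u$
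\emph{recurrent} if for all $\delta>0$ and $M$ there is a real vector
$c\in\ell^2$ such that
\begin{equation}\label{e.rec}
\{\xi>0:\|u(\xi)-c\|<\delta\}
\end{equation}
meets more than $M$ of the intervals $[2^l,2^{l+1})$. Call $u$ \emph{evenly
recurrent} if $c$ can always be chosen to vanish in the odd coordinates.

\begin{theorem}\label{t.class}
Let $u_1,\dots,u_n$ be systems, $n\ge2$. Let $\cN(b)$ be the maximum of
$\|C_b(T_1,\dots,T_n)\|_{2\to2}$ over $T_i\in\{u_i(D),u_i(D)^*\}$. Then
$\cN(b)\approx\|b\|_{BMO}$ for $b\in L^\infty(\R^n)$ if and only if at most one
$u_i$ is recurrent and none is evenly recurrent.
\end{theorem}

Every finite system is recurrent. It fails to be evenly recurrent exactly when
$\|u(\xi)-u(-\xi)\|$ is bounded below near $0$ and $\infty$, which is the
antipodal condition of Janson \cite{J} and Uchiyama \cite{U}. A smooth
Littlewood--Paley square function is not recurrent. Neither is the system
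$(\cos(s\log|\xi|),\sin(s\log|\xi|))$ of imaginary powers, with values in
$L^2([0,1],ds)^2$.

The lower bounds rest on two ideas. In a nonrecurrent variable, a Gaussian
semigroup built from $u$ makes different scales almost orthogonal. In the
remaining variable we use an uncertainty principle in the spirit of \cite{U}. As
in \cite{FL}, it is essential that a weaker norm of $b$ may be assumed small. For
the counterexamples we adapt the doubly ordered tree of \cite{LPR,DPV}, with
diagonal weights as in \cite{ADPP,DPV,MLZ}. Those papers use analyticity, or its
dyadic model, to bound the commutator. We choose the weights so that small gaps
in the spectrum suffice.

Section 2 collects four lemmas in one variable. Section 3 proves the positive
results and Section 4 the negative ones. The embedding inequality needed in
Section 4 is in the appendix. We write $A\lesssim B$ for $A\le CB$, where $C$ may
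depend on $n$, $p$ and the given multipliers, and $A\approx B$ if also
$B\lesssim A$. Operator norms without a subscript are taken on $L^2$.

\section{Observations in one variable}

Let $\cK$ be the set of scalar symbols with $|\xi^rm^{(r)}(\xi)|\le1$ for
$\xi\ne0$ and $0\le r\le4$. The operator $H_\eps$ represents all of them at once.

\begin{lemma}\label{l.eps}
Let $1<p<\infty$. Let $X$ be bounded on $L^p(\R^n)$ and commute with the
modulations $e^{iax_i}$, $a\in\R$. Put $\nu(m)=\|[X,m(D_i)]\|_{p\to p}$. Then
$\nu(m_\eps)\approx\sup_{m\in\cK}\nu(m)$.
\end{lemma}

\begin{proof}
Let $I$ range over the intervals $\pm[2^j,2^{j+1})$, and put $a_I=\pm2^j$. Let
$\nu_*$ be the supremum of $\nu(\sum_I\pm\one_I)$ over all signs. We compare both
quantities with $\nu_*$.

Call an operator $Y$ between spaces $L^p(\ell^2)$ \emph{$\alpha$-controlled} if
$Y$ has norm $\lesssim1$ and $[X,Y]$ has norm $\lesssim\alpha$, with $X$ acting
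coordinatewise. This property passes to products of boundedly many factors, to
averages, and to $\ell^2$ valued extensions. We have three supplies of such
operators.
\begin{itemize}
\item[(a)] A diagonal matrix of modulations, or of bounded constants, is
$0$-controlled.
\item[(b)] If all sums $\sum\pm m_I(D)$ are $\alpha$-controlled, then so are the
column and the row with entries $m_I(D)$, by Khintchine's inequality.
\item[(c)] If $H$ is $\alpha$-controlled, then so is $\diag(\one_{J_I}(D))$ for
any intervals $J_I$. This follows from (a), because
$2\cdot\one_{(a,a')}(\xi)=\sgn(\xi-a)-\sgn(\xi-a')$.
\end{itemize}
Let $\mathbf P$ be the column and $\mathbf P^*$ the row with entries
$\one_I(D)$. These two operators and $H$ are $\nu_*$-controlled.

For $m\in\cK$ we have $m(D)=\mathbf P^*\diag((m\one_I)(D))\mathbf P$ and
\[
m\one_I=m(a_I)\one_I+\int_1^2a_Im'(a_Is)\one_{a_I[s,2)}\,ds .
\]
Hence $\sup_\cK\nu\lesssim\nu_*$. Conversely, write
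$\sum\pm\one_I=\sum\psi_I(\pm\one_I)\psi_I$ with smooth bumps $\psi_I$ equal to
$1$ on $I$. Since $\sgn\in\cK$, (b) and (c) give $\nu_*\lesssim\sup_\cK\nu$.

Next, $m_\eps(\xi)=\sum_{I,I'}\sigma_{I,I'}\one_I(\xi)\one_{I'}(\xi-a_I)$ with
$|\sigma_{I,I'}|\le1$. With $U=\diag(e^{-ia_Ix})$ this reads
\[
H_\eps=\mathbf P^*U^*\mathbf P^*\diag(\sigma_{I,I'})\mathbf PU\mathbf P .
\]
So $H_\eps$ is bounded on $L^p$, as is known from \cite{SS}, and
$\nu(m_\eps)\lesssim\nu_*$.

Finally, $\nu$ does not change when a symbol is translated. Let signs $\sigma_k$,
$k\in\mathbb Z$, be given. Since every word occurs in $\eps$, there is a sequence
of $j\to\infty$ along which
\begin{equation}\label{e.limit}
m_\eps(2^j+\cdot)\longrightarrow
\eps_1\one_{(-\infty,0)}+\sum_k\sigma_k\one_{[2^k,2^{k+1})}\qquad\text{a.e.}
\end{equation}
The operators converge weakly on $L^p$, so the limit has $\nu\le\nu(m_\eps)$.
Subtracting the limit for $-\sigma$ gives
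$\nu(\sum\sigma_k\one_{[2^k,2^{k+1})})\le\nu(m_\eps)$. The same argument at
$-2^j$ treats the negative intervals. Thus $\nu_*\le2\nu(m_\eps)$.
\end{proof}

\noindent\emph{Remark.} Let $N_j\to\infty$. Replace $\eps_{j-k}$ by $1$ in the
definition of $m_\eps$ unless $j\ge10$ and $|k|<\min(N_j,j/2)$. The proof is
unchanged, with $1$ for $\eps_1$ in \eqref{e.limit}, and so is the proof of
Theorem~\ref{t.one}. The new symbol has variation $O(N_j)$ on $[2^j,2^{j+1}]$.

\medskip
From now on, functions may take values in Hilbert spaces. If the multiplier $K$
has an operator valued symbol, $[X,K]$ means $(X\otimes I)K-K(X\otimes I)$.
Commutators with different multipliers may be taken in any order.

Let $I=\sum_l\Delta_l$ be a smooth, real and even Littlewood--Paley
decomposition, the symbol of $\Delta_l$ being supported in
$2^{l-1}\le|\xi|\le2^{l+1}$. Put $S_l=\sum_{j\le l-4}\Delta_j$. Its symbol is $1$
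for $|\xi|\le2^{l-4}$ and $0$ for $|\xi|\ge2^{l-3}$. In the next two lemmas, $X$
is multiplication by a bounded operator valued function on $\R$ whose spectrum is
a compact subset of $\R\setminus\{0\}$. We write $X_l$ for multiplication by
$\Delta_lX$, and
\[
\Lambda X=\sum_l(X_lS_l+S_lX_l).
\]

\begin{lemma}\label{l.para}
If $u$ is a system and $K$ is $u(D)$ or $u(D)^*$, then
$\|[X-\Lambda X,K]\|\lesssim\sup_l\|X_l\|$.
\end{lemma}

\begin{proof}
As $S_lX_lS_l=0$, we have $X-\Lambda X=\sum_l(I-S_l)X_l(I-S_l)$. Therefore
\[
[X-\Lambda X,K]=\sum_{s\ge-4}\sum_l(I-S_l)[X_l,K\Delta_{l+s}](I-S_l).
\]
The function $\Delta_lX$ has Lipschitz constant $\lesssim2^l\|X_l\|$, and the
kernel of $K\Delta_j$ has first absolute moment $\lesssim2^{-j}$. So each term
has norm $\lesssim2^{-s}\|X_l\|$. Its input and output frequencies are of size
$\approx2^{l+s}$, so the terms with a fixed $s$ are almost orthogonal.
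\end{proof}

\begin{lemma}\label{l.bloch}
If the system $u$ is not evenly recurrent, then
$\sup_l\|X_l\|\lesssim\|[X,u(D)]\|$.
\end{lemma}

\begin{proof}
Let $\delta$ and $M$ witness the hypothesis. Let $c^e$ be the vector $c$ with its
odd coordinates set to zero. Then
$\|u(\eta)-c^e\|^2\le\frac12\sum_\pm\|u(\pm\eta)-c\|^2$.

Fix $\zeta\ne0$ and apply this with $c=u(\zeta)$. For any $r_0$, one of the
points $\eta=\pm2^{-r}\zeta$, $r_0\le r\le r_0+M$, satisfies
$\|u(\eta)-u(\zeta)\|\ge\delta$. Taking for $r_0$ a large constant, we get
$\|u(\eta+\zeta)-u(\eta)\|\ge\delta/2$. Choose intervals $I$ and $I'$ of equal
length $\approx|\zeta|$, centered at $\eta+\zeta$ and $\eta$, on which $u$ stays
within $\delta/8$ of its central values. The operator $Y=\one_I(D)X\one_{I'}(D)$
then satisfies
\[
\|[X,u(D)]\|\ge\|[Y,u(D)]\|\ge\tfrac\delta4\|Y\|.
\]
Take a bump $\widehat f$ of integral $2\pi$ in the middle quarter of $I'$. Take a
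bump $\widehat g$ in $I$ that equals $1$ on the middle half. Then
$\|f\|_2\|g\|_2\lesssim1$. Put $\kappa(x)=(f\bar g)(-x)$. Testing $Y$ on
translates of $f$ and $g$ gives $\|X*\kappa\|_\infty\lesssim\|Y\|$. Moreover,
$\widehat\kappa=1$ on an interval of length $\approx|\zeta|$ centered at $\zeta$.
Boundedly many such intervals cover the spectrum of $\Delta_lX$, and a smooth
partition of unity completes the proof.
\end{proof}

The last lemma is the uncertainty principle. It says that if both $h$ and $Vh$
are concentrated, then $h$ has a small integral.

\begin{lemma}\label{l.up}
Let $v$ be a system with $v(-\xi)=-v(\xi)$ and $\|v(\xi)\|=1$, and let $V=v(D)$.
For $h\in L^2(\R)$ and $\bh\in L^2(\R;\ell^2)$ put $W=|h|+\|\bh\|$, and assume
that $J=\int(W^{2/3}+W^2)<\infty$. Then for all $L\ge1$,
\[
\Bigl|\int h\Bigr|\lesssim L^{-1/2}J+e^LJ^{1/2}\|Vh-\bh\|_2 .
\]
\end{lemma}

\begin{proof}
Assume $J>0$, and note that $\int W\le J$. The operator $R=iV$ preserves real
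functions, and $R^*R=I$. Multiply $h$ and $\bh$ by suitable unimodular constants
and take real parts, keeping the same $W$. We may then assume that $h$ and $\bh$
are real, that $|h|+\|\bh\|\le W$, and that the error is $e=Rh-\bh$.

A subscript $y$ denotes the Poisson extension to height $y$. Put
$c=(a,\mathbf a)=(h_y,\bh_y)/W_y$. The function $W_y(1-\|c\|^2)$ is nonnegative,
and its Laplacian is $-2W_y\|\nabla c\|^2$. So $W_y$ dominates the Green
potential of $2W_y\|\nabla c\|^2$. Evaluate this at $(0,Y)$, multiply by $Y$, and
let $Y\to\infty$. Fatou's lemma gives
$\iint yW_y\|\nabla c\|^2\,dx\,dy\lesssim J$. Define
\[
r(x,y)=\int\frac{W_y(x-s)\,\|c(x-s,y)-c(x,y)\|}{y(1+|s|/y)^6}\,ds .
\]
For $0\le\tau\le1$, Harnack's inequality gives
$W_y(x-s)\lesssim(1+|s|/y)^2\sqrt{W_y(x)W_y(x-\tau s)}$. Writing the difference
of $c$ as an integral of $\nabla c$ and using Minkowski's inequality, we obtain
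\begin{equation}\label{e.energy}
\iint\frac{r^2}{W_y}\,\frac{dx\,dy}y\lesssim J .
\end{equation}

Let $\Psi_y=\psi(yD)$, where $\psi\in C_c^\infty(\R\setminus\{0\})$ is real and
even, with $\int_0^\infty\psi(y)^2\,dy/y=1$. Each of $\Psi_y$, $R\Psi_y$ and
$R^*\Psi_y$ is the Poisson extension followed by convolution with a kernel of
size $\lesssim y^{-1}(1+|s|/y)^{-6}$. Put $p=\Psi_yW$ and $\mathbf p=R\Psi_yW$.
Freezing $c$ at the point $(x,y)$, we find that, up to errors $O(r)$,
\[
\Psi_yh=ap,\qquad\Psi_y\bh=\mathbf ap,\qquad R\Psi_yh=a\mathbf p,\qquad
R^*\Psi_y\bh=-\langle\mathbf a,\mathbf p\rangle .
\]
Since $R^*e=h-R^*\bh$, it follows that
\[
a\mathbf p-\mathbf ap=\Psi_ye+O(r),\qquad
ap+\langle\mathbf a,\mathbf p\rangle=\Psi_yR^*e+O(r).
\]
Multiply the second relation by $a$, and subtract the inner product of the first
with $\mathbf a$. The left side becomes $\|c\|^2p$. Hence
\begin{equation}\label{e.point}
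|\Psi_yh|\lesssim r+\|c\|\,|p|\lesssim r+\|\Psi_ye\|+|\Psi_yR^*e| .
\end{equation}

Let $\cM$ be the maximal operator, and put
$\omega=\min\{1,(2+L^{-1}\log\cM W)_+\}$. The weak type inequality gives
$\|\omega\|_2^2\lesssim e^{2L}J$. By Coifman and Rochberg \cite{CR},
$\|\log\cM W\|_{BMO(\R)}\lesssim1$. So $d\mu=|\Psi_y\omega|^2dx\,dy/y$ has
Carleson constant $\lesssim L^{-2}$ and mass $\lesssim e^{2L}J$. By Carleson's
lemma,
\[
\int W_y\,d\mu\lesssim
J\int_0^\infty\min\{e^{2L},L^{-2}\lambda^{-1},L^{-2}\lambda^{-2}\}\,d\lambda
\lesssim J/L .
\]
Combine this with \eqref{e.energy} and \eqref{e.point} to get
\[
\Bigl|\int h\omega\Bigr|=\Bigl|\iint\Psi_yh\,\Psi_y\omega\,\frac{dx\,dy}y\Bigr|
\lesssim L^{-1/2}J+e^LJ^{1/2}\|e\|_2 .
\]
Finally, $\omega=1$ a.e.\ on $\{W\ge e^{-L}\}$, so that
$\int|h|(1-\omega)\le e^{-L/3}J$.
\end{proof}

\section{Proof of the characterizations}

We use two standard forms of the Chang--Fefferman duality theorem \cite{CF}. Let
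$w$ be the Meyer wavelet \cite{M}, and let $w_R$ be the corresponding tensor
basis, indexed by dyadic rectangles. First,
\begin{equation}\label{e.cf1}
\|b\|_{BMO}^2\approx\sup_U|U|^{-1}\sum_{R\subset U}|\langle b,w_R\rangle|^2,
\end{equation}
the supremum being over open sets of finite measure. Second, write
$\Delta_\bl=\Delta_{l_1}\otimes\dots\otimes\Delta_{l_n}$, and let $\bl(R)=\bl$ if
$R$ has sides $2^{-l_i}$. Then for $\gamma_R\ge0$,
\begin{equation}\label{e.cf2}
\sum_R|R|\,\gamma_R\sup_R|\Delta_{\bl(R)}b|\lesssim
\|b\|_{BMO}\Bigl\|\Bigl(\sum_R\gamma_R^2\one_R\Bigr)^{1/2}\Bigr\|_1 .
\end{equation}

Each of the norms that we compare is a supremum of $|\int bh|$ over a translation
invariant subset of $\mathcal D_0$. Suppose that kernels $\kappa_r$ are bounded
in $L^1$ and satisfy
\begin{equation}\label{e.approx}
\int(b*\kappa_r)h\longrightarrow\int bh\qquad(h\in\mathcal D_0).
\end{equation}
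Then each norm of $b$ is comparable to the supremum over $r$ of the same norm of
$b*\kappa_r$. For bounded $b$ we can use the kernels of
$\sum_{\max|l_i|\le r}\Delta_\bl$. So until Section~\ref{s.single} we assume that
$b$ is bounded and has compact spectrum disjoint from the coordinate hyperplanes.

For $A\subset\{1,\dots,n\}$, split $\bl$ into $\bl'=(l_i)_{i\in A}$ and
$\bl''=(l_i)_{i\notin A}$, and split $x$ in the same way. Suppose that $g_\bl$
has spectrum in $\prod[-2^{l_i+2},2^{l_i+2}]$, that $|g_\bl|\le G_{\bl''}$, and
that $F_{\bl'}\ge0$. Then
\begin{equation}\label{e.P}
\sum_\bl\int|\Delta_\bl b|\,F_{\bl'}\,|g_\bl|\lesssim
\|b\|_{BMO}\|F\|_{L^2(\ell^2)}\|G\|_{L^2(\ell^2)} .
\end{equation}
To see this, let $\cM$ be the strong maximal operator. The condition on the
spectrum gives $\sup_R|g_\bl|\lesssim\inf_R\cM G_{\bl''}$ when $\bl(R)=\bl$. So
the average $\gamma_R$ of $F_{\bl'}|g_\bl|$ over $R$ is
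$\lesssim\cM F_{\bl'}\,\cM G_{\bl''}$ on $R$. Now apply \eqref{e.cf2} and the
Cauchy--Schwarz inequality.

Applying $\Lambda$ to $M_b$ in every variable produces the sum over $A$ of the
paraproducts $\pi_A=\sum_\bl S_{\bl'}M_{\Delta_\bl b}S_{\bl''}$. If
$\widetilde\Delta_l$ is the projection onto $2^{l-2}\le|\xi|<2^{l+2}$, then
\begin{equation}\label{e.pi}
\langle\pi_Af,g\rangle=\sum_\bl\int\Delta_\bl b\cdot
S_{\bl''}\widetilde\Delta_{\bl'}f\cdot
\overline{S_{\bl'}\widetilde\Delta_{\bl''}g}.
\end{equation}
So $\|\pi_A\|\lesssim\|b\|_{BMO}$ by \eqref{e.P}. Our weaker norm is
\[
\beta(b)=\max_{A\ne\emptyset}\ \sup_{\bl',x'}\|\Delta_{\bl'}b(x',\cdot)\|_{BMO},
\]
where the $BMO$ norm in zero variables is the absolute value. Testing on tensor
products shows that $\beta(b)\lesssim\|b\|_{BMO}$.

Let each $K_i$ be the operator of a system, or its adjoint. Write
$I=\Lambda+(I-\Lambda)$ in each variable. In every term that contains a factor
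$I-\Lambda$, use Lemma~\ref{l.para} successively in the variables with this
factor, and use the paraproduct bound in the others. The result is
\begin{equation}\label{e.dec}
\Bigl\|C_b(K_1,\dots,K_n)-\sum_A[\cdots[\pi_A,K_1],\dots,K_n]\Bigr\|
\lesssim\beta(b).
\end{equation}
In particular $\|C_b(K_1,\dots,K_n)\|\lesssim\|b\|_{BMO}$. This is the upper
bound in Theorem~\ref{t.class}.

\subsection{The Main Line of the Argument}

We prove the lower bound in Theorem~\ref{t.class} for all $n\ge1$, by induction.
Assume that $u_1$ is not evenly recurrent and that $u_2,\dots,u_n$ are not
recurrent. Write $T_i=u_i(D_i)$.

Fix a real even $q\in C_c^\infty(-1,1)$ of mean zero, with $\widehat q\ne0$ on
the support of $\widehat w$. Let $Q$ be the operator of the system
$(\widehat q(2^k\xi))_{k\in\mathbb Z}$, and set
\[
\Gamma_b=C_b(Q,\dots,Q).
\]
For an operator $X$ define
\[
\mathcal L_iX=\tfrac12\bigl([X,T_i^*]T_i-T_i^*[X,T_i]\bigr),\qquad
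\sS_i^t=e^{-t\mathcal L_i}.
\]
These maps commute with each other and with multipliers acting on either side.
Summing the exponential series gives $\sS_i^tX=\Phi(D_i)^*(X\otimes I)\Phi(D_i)$,
where
\[
\Phi=e^{-t\|u_i\|^2/2}\bigoplus_{r\ge0}\Bigl(\frac{t^r}{r!}\Bigr)^{1/2}
u_i^{\otimes r},\qquad
\langle\Phi(\xi),\Phi(\eta)\rangle=e^{-t\|u_i(\xi)-u_i(\eta)\|^2/2}.
\]
So $\sS_i^t$ is a contraction, and
$I-\sS_i^t=\int_0^t\sS_i^s\mathcal L_i\,ds$.

Call a symmetric measurable set $Z\subset\R$ \emph{transient} for $u_i$ if there
are $\delta>0$ and $M$ such that, for every $c$, the part of the set
\eqref{e.rec} lying in $Z$ meets at most $M$ dyadic intervals. We need three
estimates.
\begin{itemize}
\item[(i)] $\beta(b)\lesssim\cN(b)$.
\item[(ii)] If $Z$ is transient for $u_i$, then for positive integers $t$,
\[
\|\one_Z(D_i)(\sS_i^t\Gamma_b)\one_Z(D_i)\|\le\alpha_t\|b\|_{BMO}+C_t\beta(b),
\qquad\text{where }\lim_{t\to\infty}\alpha_t=0.
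\]
\item[(iii)] If $V$ is as in Lemma~\ref{l.up} and acts in $x_1$, then
$\|b\|_{BMO}\lesssim\|[\Gamma_b,V^*]\|$.
\end{itemize}
For (i), apply Lemma~\ref{l.bloch} successively in the variables of $A$, and then
use the induction hypothesis in the remaining variables, if there are any. The
other two estimates are proved below.

Suppose that the lower bound fails. Take a sequence of symbols with
$\|b\|_{BMO}=1$ and $\cN(b)\to0$. By (i), $\beta(b)\to0$. Call a symbol $m$
\emph{negligible} if $[\Gamma_b,m(D_1)]$ and $[\Gamma_b,m(D_1)^*]$ tend to zero
in norm along this sequence. We construct a negligible $v$ as in
Lemma~\ref{l.up}, which contradicts (iii).

First, $u_1$ is negligible. Let $T$ be $T_1$ or $T_1^*$, and apply the identity
\[
I=\prod_{i\ge2}(I-\sS_i^t)+\sum_{i\ge2}\sS_i^t\prod_{2\le j<i}(I-\sS_j^t)
\]
to $[\Gamma_b,T]$. Since
$\|\mathcal L_2\cdots\mathcal L_n[M_b,T]\|\lesssim\cN(b)$, we get
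\[
\|[\Gamma_b,T]\|\lesssim t^{n-1}\cN(b)+\sum_{i\ge2}\|\sS_i^t\Gamma_b\|.
\]
For $i\ge2$ the whole line is transient. By (ii), the upper limit of the right
side is $O(\alpha_t)$, and $t$ is arbitrary.

Negligible symbols are closed under products, adjoints, and deleting or
concatenating coordinates. By polynomial approximation, a continuous function of
a real scalar negligible symbol is negligible. Let $u^o$ be the odd part of
$u_1$. Then $u^o$ and $\tau=\|u^o\|^2$ are negligible.

Let $\delta$ and $M$ witness that $u_1$ is not evenly recurrent, and put
$Z=\{\tau<\delta^2/4\}$. If $\xi\in Z$ and $\|u_1(\xi)-c\|<\delta/2$, then
$\|u_1(\xi)-c^e\|<\delta$. So $Z$ is transient for $u_1$. As $u_1$ is negligible,
$(I-\sS_1^t)\Gamma_b\to0$ for each $t$. Hence (ii) gives
$\one_Z(D_1)\Gamma_b\one_Z(D_1)\to0$.

Let $\chi=G(\tau)$, where $G$ is real and smooth, $G(0)=1$, and $G=0$ on
$[\delta^2/4,\infty)$. Then $\chi$ is negligible and
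$\chi(D_1)\Gamma_b\chi(D_1)\to0$. Therefore $\Gamma_b\chi^2(D_1)$ and
$\chi^2(D_1)\Gamma_b$ both tend to zero, so $\chi^2\sgn$ is negligible. The
function $\tau+\chi^4$ is bounded below. Thus
\[
v=(\tau+\chi^4)^{-1/2}\,(u^o,\chi^2\sgn)
\]
is a negligible odd system of norm one, as required.

\subsection{Proof of the Estimate (ii)}

By \eqref{e.dec}, it suffices to prove (ii) with $\pi_A$ in place of $\Gamma_b$.
Taking adjoints replaces $A$ by its complement and $b$ by $\bar b$, so we may
assume that $i\notin A$. Let $\|f\|_2=\|g\|_2=1$ and put $F=(\Phi\one_Z)(D_i)f$.
We must estimate $\langle\pi_AF,(\Phi\one_Z)(D_i)g\rangle$.

Cut each interval $\pm[2^j,2^{j+1})$ into $t$ equal pieces. On each piece that
meets $Z$, replace the function $\Phi$ acting on $g$ by its value at one point of
$Z$ in that piece. Since
$\|\Phi(\xi)-\Phi(\eta)\|\le\sqrt t\,\|u_i(\xi)-u_i(\eta)\|$, the error is
$O(t^{-1/2}\|b\|_{BMO})$.

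There are $8t$ pieces $P$ in $\{1/4\le|\xi|<4\}$. By \eqref{e.pi}, what remains
is a sum over these pieces of the expressions
\begin{equation}\label{e.piece}
\sum_\bl\int\Delta_\bl b\cdot
S_{\bl''}\langle\widetilde\Delta_{\bl'}F,\phi_{l_i}\rangle\cdot
\overline{S_{\bl'}g_{\bl''}},\qquad
g_{\bl''}=\one_{Z\cap2^{l_i}P}(D_i)\widetilde\Delta_{\bl''}g .
\end{equation}
Here $\phi_l$ is the value chosen on $2^lP$, and $\phi_l=0$ if that piece misses
$Z$.

Put $\eta=e^{-t\delta^2/2}$. By transience, for each $l$ we have
$|\langle\phi_l,\phi_j\rangle|\le\eta$ for all but $M$ indices $j$. Suppose that
a unit vector has inner product larger than $\sqrt{2\eta}$ in modulus with $k$ of
the $\phi_l$. Add these $k$ vectors with suitable phases. This gives
$2\eta k^2\le kM+\eta k^2$, so $k\le M/\eta$. Hence, at every point of $\R^n$,
\[
|\langle\widetilde\Delta_{\bl'}F,\phi_l\rangle|\le
\sqrt{2\eta}\,\|\widetilde\Delta_{\bl'}F\|+e_{\bl',l},\qquad
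\sum_le_{\bl',l}^2\le\frac M\eta\|\widetilde\Delta_{\bl'}F\|^2 .
\]

Insert this in \eqref{e.piece}, and dominate $S_{\bl''}$ by $\cM$. By
\eqref{e.P} with $G_{\bl''}=C\cM g_{\bl''}$, the first term contributes
$O(\sqrt\eta\,\|b\|_{BMO})$. For the second term, fix $l_i$ and $x_i$ and apply
\eqref{e.P} in the other $n-1$ variables, where the symbol has $BMO$ norm at most
$\beta(b)$. The Cauchy--Schwarz inequality in $(l_i,x_i)$ then gives
$O(\sqrt{M/\eta}\,\beta(b))$. This proves (ii) with
$\alpha_t=C(t^{-1/2}+te^{-t\delta^2/4})$.

\subsection{Proof of the Estimate (iii)}

Let $\|b\|_{BMO}=1$ and $c_R=\langle b,w_R\rangle$. By \eqref{e.cf1} there are an
open set $U$ and finitely many rectangles $R\subset U$ with
$\sum|c_R|^2\approx|U|$. Only these rectangles appear below.

Define a Schwartz function $\theta$ by $q*\theta=w$, and form $\theta_R$ from
$\theta$ as $w_R$ is formed from $w$. For $\mathbf k\in\mathbb Z^n$, let
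$g_{\mathbf k}=\sum c_R\theta_R$, summed over the $R$ with sides $2^{k_i}$. Put
\[
g=(g_{\mathbf k}),\qquad h=\Gamma_b^*g,\qquad\bh=\Gamma_b^*Vg .
\]
The component $\mathbf k$ of $\Gamma_b$ sends the constant $1$ to
$(-1)^nQ_{\mathbf k}b$, where $Q_{\mathbf k}=\prod_i\widehat q(2^{k_i}D_i)$.
Moreover $Q_{\mathbf k}\theta_R=w_R$ when $R$ has sides $2^{k_i}$. Therefore
\begin{equation}\label{e.mean}
\Bigl|\int h\Bigr|=\sum|c_R|^2\approx|U|,\qquad
\|Vh-\bh\|_2\lesssim\|[\Gamma_b,V^*]\|\,|U|^{1/2}.
\end{equation}

Both $\theta_R$ and $V\theta_R$ decay rapidly away from $R$, uniformly in $R$.
Cut them along $R$ and the sets $2^sR\setminus2^{s-1}R$, $s\ge1$. This writes
each of $g$ and $Vg$ as a sum $\sum_{s\ge0}g^s$ with
$\|g^s\|_2\lesssim2^{-3ns}|U|^{1/2}$. Since $q$ is supported in $(-1,1)$, the
function $\Gamma_b^*g^s$ is supported in $U_s=\bigcup2^{s+2}R$. The $L^2$ bound
for $\cM$ gives $|U_s|\lesssim2^{2ns}|U|$. As $\|\Gamma_b\|\lesssim1$, H\"older's
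inequality yields
\[
\int\|\Gamma_b^*g^s\|^{2/3}\lesssim\|g^s\|_2^{2/3}|U_s|^{2/3}
\lesssim2^{-2ns/3}|U| .
\]
So $W=|h|+\|\bh\|$ satisfies $\int(W^{2/3}+W^2)\lesssim|U|$. Apply
Lemma~\ref{l.up} on each line parallel to the first axis, and integrate in the
other variables. By \eqref{e.mean},
\[
|U|\lesssim L^{-1/2}|U|+e^L\|[\Gamma_b,V^*]\|\,|U| .
\]
A large constant $L$ gives (iii). The sufficiency in Theorem~\ref{t.class} is
proved.

\subsection{The Single Commutator}\label{s.single}

We now prove Theorem~\ref{t.one}, first for $b\in L^\infty$. By
Lemma~\ref{l.eps}, each $H_\eps$ may be replaced in turn by a supremum over
$\cK$. The symbols in $\cK$ give Calder\'on--Zygmund operators $K_i$ with uniform
constants. For such operators,
\[
\|C_b(K_1,\dots,K_n)\|_{p\to p}\lesssim\|b\|_{BMO}.
\]
This is due to Dalenc and Ou \cite{DO}; see \cite{A} for all $1<p<\infty$. It
gives both upper bounds.

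Since $\sgn\in\cK$, it remains to bound $C_b(H,H_\eps,\dots,H_\eps)$ from below.
The symbols are odd, so this operator equals its transpose. By interpolation, its
norm on $L^p$ is at least its norm on $L^2$. The sums
$\sum_k\pm\widehat q(2^k\xi)$ lie in a fixed multiple of $\cK$. Using (iii) with
$V=H$, and averaging over independent signs, we obtain
\[
\|b\|_{BMO}\lesssim\|C_b(H,Q,\dots,Q)\|
\lesssim\sup_{m_i\in\cK}\|C_b(H,m_2(D),\dots,m_n(D))\|
\lesssim\|C_b(H,H_\eps,\dots,H_\eps)\| .
\]

Now let $b\in L^1_{\rm loc}$, and suppose that one of the three norms is finite.
We claim that
\begin{equation}\label{e.crude}
\Bigl|\int bh\Bigr|\le C(b)\,|R|\,\|h\|_\infty
\end{equation}
for each tensor product $h\in\mathcal D_0$ supported in a rectangle $R$. This is
clear if $b\in BMO$. Otherwise, \eqref{e.limit} with all $\sigma_k=-\eps_1$ shows
that $C_b(H,\dots,H)$ is bounded on $L^p$; the corresponding functions $B(f,g)$
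converge uniformly and have a common compact support. For the Hilbert transform
in one variable, $B((x-a)f,h)-B(f,(x-a)h)$ is a fixed nonzero multiple of
$h\int f-f\int h$. In each variable, take for $a$ the center of the side of $R$,
and for $f$ a bump of integral one on that side. This gives \eqref{e.crude}.

Let $\varphi\in C_c^\infty(\R)$ be even with integral one, let
$\varphi_r=r^{-1}\varphi(\cdot/r)$, and put
$\kappa_r=(\varphi_{1/r}-\varphi_r)^{\otimes n}$. By \eqref{e.crude}, each
$b*\kappa_r$ is bounded. If $h\in C_c^\infty(\R)$ has mean zero, then
$h*\varphi_{1/r}\to h$ uniformly, while $h*\varphi_r$ is $O(r^{-2})$ and is
supported in an interval of length $O(r)$. So \eqref{e.crude} also gives
\eqref{e.approx}, and the theorem follows from the bounded case.

\section{Failure of the lower bound}

We prove Theorem~\ref{t.finite} and the necessity in Theorem~\ref{t.class}
together. The variables are $(x,y)$, and their frequencies are $(\xi,\eta)$.
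Consider the following property of a finite set of symbols.
\begin{itemize}
\item[(R)] For each $\delta>0$ there is $0<\rho<1/10$ as follows. There are
arbitrarily long, rationally independent sequences of positive numbers $\lambda$,
with consecutive ratios as large as we please, for which each symbol $m$ has
constants $c^\pm$ with
\[
\|m(\pm\xi)-c^\pm\|\le\delta\quad\text{whenever }|\xi-\lambda|\le2\rho\lambda
\text{ for a term }\lambda .
\]
\end{itemize}
If $u$ is a recurrent system, then $\{u,u^*\}$ has this property: thin out the
points given by \eqref{e.rec} and perturb them slightly. If $u$ is evenly
recurrent, we can take $c^+=c^-$.

The set $\mathcal F$ of Theorem~\ref{t.finite}, to which we add $H$, also has
property (R). Cut each $[2^j,2^{j+1})$ into $J$ equal parts. If $J$ is large,
independently of $j$, then on one of the parts all the functions $m(\pm\xi)$
oscillate by less than $\delta/2$. Take $\lambda$ in its middle third and
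$\rho=1/(12J)$. Then pass to a subsequence on which all the values
$m(\pm\lambda)$ converge.

\subsection{The Symbol}

For independent uniform angles $\theta_1,\theta_2,\dots$, define
\[
X_0=\tfrac12,\qquad X_k=X_{k-1}+X_{k-1}(1-X_{k-1})\cos\theta_k .
\]
This is a martingale with values in $[0,1]$. Its increments tend to zero in
$L^2$, so its limit takes the values $0$ and $1$, each with probability $1/2$.
What matters below is that each increment has degree one in its last angle.

Take the binary tree of depth $d$, and insert $N$ new vertices into every edge.
Write $t\le v$ if $t$ is $v$ or an ancestor of $v$. Give each vertex $v$ that is
not a leaf an angle $\theta_v$. For a leaf $\ell$, let $W_\ell$ be the product,
over the $d$ original edges leading to $\ell$, of $X_N$ evaluated at the angles
of the vertices inserted in that edge, in order.

As $N\to\infty$, the sum $\sum_\ell W_\ell^2$ converges in distribution to the
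number $Z_d$ of leaves joined to the root when each edge is kept with probability
$1/2$. We have $\E Z_d=1$. The probabilities $q_d$ that $Z_d>0$ satisfy $q_0=1$
and $q_{d+1}=q_d-q_d^2/4$, so $q_d\le4/(d+4)$. Since $\E Z_d^{1/2}\le q_d^{1/2}$,
we can fix $N$ with
\begin{equation}\label{e.branch}
\E\sum_\ell W_\ell^2\ge\frac{\sqrt d}2\,\E\Bigl(\sum_\ell W_\ell^2\Bigr)^{1/2}.
\end{equation}

Let $B\ge1$ bound the total degree of each $W_\ell$, as well as the sum of the
moduli of the Fourier coefficients of all the $W_\ell$. Fix $L\ge10$ with
$BL^{-\gamma}\le1$ for all the H\"older exponents involved. Apply (R) in both
variables, with $\delta=1/B$, a common $\rho$, and ratios at least $4(B+L)/\rho$.

List the vertices in depth first order, each vertex before its descendants and
left subtrees before right ones. Assign increasing frequencies $\lambda_v$ from
the first sequence in this order. Assign frequencies $\mu_v$ from the second
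sequence in the same way, but with right subtrees before left ones. Put
\[
\theta_v=\lambda_vx-\mu_vy,\qquad
b_\ell=W_\ell\,e^{i(\lambda_\ell x+\mu_\ell y)},\qquad b=\sum_\ell b_\ell .
\]
Let $P_v^1$ and $P_v^2$ be the projections onto $|\xi|<\rho\lambda_v$ and
$|\eta|<\rho\mu_v$. Their product $P_v$ projects onto a box $\Omega_v$. A
polynomial of degree at most $B$ in the angles $\theta_t$, $t<v$, has spectrum in
$\frac14\Omega_v$. The appendix proves the following.

\begin{lemma}\label{l.emb}
If $\widehat F$ vanishes on all the boxes $\pm(\lambda_v,-\mu_v)+\Omega_v$, then
\[
\sum_\ell\int W_\ell\,|P_\ell F|^2\le C\|F\|_2^2,
\]
with an absolute constant $C$.
\end{lemma}

To bound $\|b\|_{BMO}$ from below, let $\chi\ge0$ be a Schwartz function with
integral one and compact spectrum. Put $h=r^{-2}\chi(\cdot/r)\bar b$. For large
$r$, the spectrum of $h$ lies in one quadrant, so $\|h\|_{H^1}=4\|h\|_1$. By
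rational independence, the angles $\theta_v$ and $\lambda_\ell x+\mu_\ell y$ are
jointly equidistributed. Hence, as $r\to\infty$,
\[
\int bh\to\E\sum W_\ell^2,\qquad
\|h\|_1\to\E|b|\le\E\Bigl(\sum W_\ell^2\Bigr)^{1/2}.
\]
Now \eqref{e.branch} gives $\|b\|_{BMO}\ge\sqrt d/8$.

\subsection{Bounding the Commutator}

All implied constants below are independent of $d$, and all estimates remain
valid if $b$ is replaced by a sum over any set of leaves. In the first variable
let $P=P_\ell^1$, and let $G=G_\ell$ be the projection onto
$|\xi|\ge L\lambda_\ell$. For $X=M_{b_\ell}$ we have $PXP=PXG=0$, so
\[
X=XP+PX+(I-P)X(I-P-G)+XG .
\]
Call these four parts \emph{low input}, \emph{low output}, \emph{middle} and
\emph{high}. Split in the second variable in the same way. This divides
$C_b(T_1,T_2)$ into sixteen sums over $\ell$.

\subsubsection{The orthogonal terms}

If the middle part is taken in $x$, the input and output frequencies satisfy
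$\rho\lambda_\ell\le|\xi|\le(L+2)\lambda_\ell$. These ranges are disjoint for
different leaves, so the sum has norm $\lesssim\max\|b_\ell\|_\infty\le1$. The
same holds in $y$.

If we take low input in $x$ and low output in $y$, then the output has $\xi$ near
$\lambda_\ell$ and the input has $\eta$ near $-\mu_\ell$. So this sum also has
norm $\lesssim1$, and so does the one with the variables exchanged.

\subsubsection{The paraproducts}

Take low input in both variables. We may replace $T_i$ by $T_i-c_i^+$ without
changing the commutator. The output of $M_{b_\ell}P_\ell$ has frequencies in
$(\lambda_\ell,\mu_\ell)+2\Omega_\ell$, where both new symbols have norm at most
$\delta$. So, up to an operator of norm $O(B\delta)=O(1)$, the sum is
\[
f\longmapsto\sum_\ell b_\ell P_\ell F,\qquad F=(T_1-c_1^+)(T_2-c_2^+)f .
\]
The first factor is at most $\delta$ on the boxes $(\lambda_v,-\mu_v)+\Omega_v$,
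and the second is at most $\delta$ on their negatives. Removing these frequencies
from $F$ costs another $O(B\delta)$. The functions $b_\ell P_\ell F$ are
orthogonal, and $|b_\ell|^2\le W_\ell$. So Lemma~\ref{l.emb}, applied to each
coordinate of $F$, bounds the sum. For low output in both variables, take
adjoints and use $c_i^-$.

Suppose instead that $u_1$ is evenly recurrent and $u_2$ is an arbitrary system.
Choose any $\mu_v$ with the required ratios. Up to $O(1)$, the low input sum is
the commutator of $T_2$ with $\sum_\ell M_{b_\ell}P_\ell(T_1-c_1^+)$. Since
$c_1^+=c_1^-$, the factor $T_1-c_1^+$ is small on both families of boxes. So
Lemma~\ref{l.emb} applies again, and the low output sum is treated in the same
way.

\subsubsection{The high terms}

If $T_1$ is of H\"older type, then $\|[e^{i\zeta x},T_1]G_\ell\|\lesssim
L^{-\gamma}$ for $|\zeta|\le2\lambda_\ell$. So each sum that is high in $x$ has
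norm $\lesssim BL^{-\gamma}\le1$. The same holds in $y$. This covers all systems,
and it covers $H$.

Now let $T_1=m(D)$ be of Marcinkiewicz type. Let $Y_\ell$ be multiplication by an
operator valued function of $x$ with spectrum in $|\xi|\le2\lambda_\ell$. We
claim that
\begin{equation}\label{e.high}
\Bigl\|\sum_\ell[Y_\ell,T_1]G_\ell\Bigr\|\lesssim
\max_{\mathcal S}\Bigl\|\sum_{\ell\in\mathcal S}[Y_\ell,H]\Bigr\|,
\end{equation}
where $\mathcal S$ ranges over sets of leaves. Cut the $\xi$ axis at the points
$\pm2^j$ and $\pm L\lambda_\ell$. On inputs with frequencies in one piece $I$,
the operator is $\sum_{\ell\in\mathcal S}[Y_\ell,T_1]$ for some $\mathcal S$. The
output frequencies lie in $I^*$, the union of the dyadic interval containing $I$
and its two neighbors. So we may replace $m$ by $m\one_{I^*}$. This function is
an integral of translates of $\sgn$ against a measure of total variation $O(1)$,
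and the $Y_\ell$ commute with modulations. As the sets $I^*$ have bounded
overlap, \eqref{e.high} follows.

Let $K(T_1,T_2)$ be the maximum over $\mathcal S$ of
$\|\sum_{\ell\in\mathcal S}C_{b_\ell}(T_1,T_2)\|$. For either type of symbol, the
terms that are high in $x$ add up to $O(1+K(H,T_2))$. Those that are high in $y$
add up to $O(1+K(T_1,H))$. The term that is high in both is $O(1+K(H,H))$; for
two Marcinkiewicz symbols, apply \eqref{e.high} twice. Terms that are high in a
variable carrying $H$ are $O(1)$. So we obtain in turn $K(H,H)\lesssim1$, then
$K(H,T_2)+K(T_1,H)\lesssim1$, and finally $K(T_1,T_2)\lesssim1$.

\medskip
This proves Theorem~\ref{t.finite}, and the necessity in Theorem~\ref{t.class}
for $n=2$. For $n>2$, put the offending systems among the first two variables and
multiply $b$ by $e^{i(x_3+\dots+x_n)}$. The commutators are then tensor products
and remain bounded. The same test function argument gives
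$\|b\|_{BMO}\gtrsim\sqrt d$. In particular, Theorem~\ref{t.one} cannot hold with
two Hilbert transforms, for any $n$.

\appendix
\section{An Embedding for Functions with Spectral Gaps}

Inequalities like Lemma~\ref{l.emb} are proved for analytic functions in
\cite{LPR}, and for a dyadic analogue in \cite{DPV}. Here the spectrum is only
required to avoid a family of small boxes.

\begin{proof}[Proof of Lemma~\ref{l.emb}]
Let $\hat v$ be the parent of $v$, and let $n(v)$ be the number of leaves
$\ell\ge v$. For $v\le\ell$, let $W_\ell^v$ be the average of $W_\ell$ over all
angles except the $\theta_t$ with $t<v$. The construction gives
\[
W_\ell^\ell=W_\ell,\qquad0\le W_\ell^v\le1/n(v),\qquad
W_\ell^v-W_\ell^{\hat v}=A_{v,\ell}\cos\theta_{\hat v},
\]
where $W_\ell^{\hat v}$ and $A_{v,\ell}$ have spectrum in
$\frac14\Omega_{\hat v}$. So if $v\le t\le\ell$, every frequency of
$W_\ell^t-W_\ell^v$ has $|\xi|>\lambda_v/2$ and $|\eta|>\mu_v/2$. Consequently
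\begin{equation}\label{e.cond}
\int W_\ell^tF_1\overline{F_2}=\int W_\ell^vF_1\overline{F_2}
\end{equation}
if $F_1$ and $F_2$ both lie in the range of $P_v^1$, or both in the range of
$P_v^2$.

Put $F_v=(P_v-P_{\hat v})F$, and $F_v=P_vF$ at the root. Then
$P_\ell F=\sum_{v\le\ell}F_v$. If $t<\hat v$ and $v\le\ell$, then by
\eqref{e.cond},
\[
\int W_\ell F_t\overline{F_v}=\int W_\ell^{\hat v}F_t\overline{F_v}
+\int A_{v,\ell}\cos\theta_{\hat v}\,F_t\overline{F_v}=0 .
\]
Indeed, $W_\ell^{\hat v}F_t$ has spectrum in $\Omega_{\hat v}$, and
$A_{v,\ell}\cos\theta_{\hat v}F_t$ has spectrum in the two excluded boxes at
$\hat v$. Now separate the vertices of even and odd depth. With
$Y_v=\sum_{\ell\ge v}W_\ell^v\le1$, we obtain
\[
\sum_\ell\int W_\ell|P_\ell F|^2\le2\sum_v\int Y_v|F_v|^2 .
\]
The root contributes at most $2\|F\|_2^2$. For the other vertices,
\[
F_v=(P_v^1-P_{\hat v}^1)P_v^2F+(P_v^2-P_{\hat v}^2)P_{\hat v}^1F .
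\]
Reflecting the tree exchanges the roles of the variables. So it suffices to prove
\begin{equation}\label{e.half}
\sum_v\int Y_v|(P_v^1-P_{\hat v}^1)Z_vF|^2\lesssim\|F\|_2^2,\qquad
Z_v\in\{P_v^2,P_{\hat v}^2\}.
\end{equation}

Let $t^+$ be the successor of $t$ in the order of the $\lambda$'s, and put
$D_t=P_{t^+}^1-P_t^1$. Then $P_v^1-P_{\hat v}^1$ is the sum of the $D_t$ with
$\lambda_{\hat v}\le\lambda_t<\lambda_v$. For these $t$, the spectrum of $Y_v$
lies in $|\xi|\le\rho\lambda_{t^+}/4$. So nonadjacent blocks are orthogonal for
the weight $Y_v$. Since $\sum_t\|D_tF\|_2^2\le\|F\|_2^2$, the estimate
\eqref{e.half} follows if we show, for each fixed $t$ and all $G\in L^2$, that
\[
\sum_{v:\ \lambda_{\hat v}\le\lambda_t<\lambda_v}\int Y_v|Z_vG|^2
\lesssim\|G\|_2^2 .
\]

At most two vertices in this sum are children of $t$, and each contributes at
most $\|G\|_2^2$. The others are the right children of those ancestors of $t$
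that have $t$ in their left subtree. Call them $v_1,v_2,\dots$, starting from the
root. Let $i<j$, and let $s$ be the left sibling of $v_i$. Then $s\le\hat v_j$
and $\mu_{v_i}<\mu_s$, so $Z_{v_j}Z_{v_i}=Z_{v_i}$. By \eqref{e.cond},
\[
\int Y_{v_j}|Z_{v_i}G|^2=\sum_{\ell\ge v_j}\int W_\ell^s|Z_{v_i}G|^2
\le\frac{n(v_j)}{n(s)}\|G\|_2^2\le2^{i-j}\|G\|_2^2 .
\]
Thus the operators $R_i=Y_{v_i}^{1/2}Z_{v_i}$ satisfy
$\|R_jR_i^*\|\le2^{-|i-j|/2}$. The norm of $\sum R_i^*R_i$ equals that of the
operator matrix $(R_jR_i^*)$, which is bounded by Schur's test.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADPP} E.~Abakumov, K.~Domelevo, S.~Petermichl and A.~Poltoratski.
``Invariant sets of the double Hilbert transform.'' arXiv:2609.15155.

\bibitem{A} E.~Airta. ``Two-weight commutator estimates: general multi-parameter
framework.'' \emph{Publ. Mat.} \textbf{64} (2020).

\bibitem{BaP} K.~Bampouras and K.-M.~Perfekt. ``Recovering product BMO from
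Schatten Hankel operators.'' arXiv:2604.26722.

\bibitem{BP} O.~Blasco and S.~Pott. ``Dyadic BMO on the bidisk.''
\emph{Rev. Mat. Iberoamericana} \textbf{21} (2005).

\bibitem{CF} S.-Y.~A.~Chang and R.~Fefferman. ``Some recent developments in
Fourier analysis and $H^p$-theory on product domains.''
\emph{Bull. Amer. Math. Soc.} \textbf{12} (1985).

\bibitem{CR} R.~R.~Coifman and R.~Rochberg. ``Another characterization of BMO.''
\emph{Proc. Amer. Math. Soc.} \textbf{79} (1980).

\bibitem{DO} L.~Dalenc and Y.~Ou. ``Upper bound for multi-parameter iterated
commutators.'' \emph{Publ. Mat.} \textbf{60} (2016).

\bibitem{DPV} K.~Domelevo, S.~Petermichl and A.~Volberg. ``Strips and iterated
commutators, a counterexample to the characterization of symbols of repeated
commutators of dyadic shift by Chang--Fefferman class.'' arXiv:2612.39583.

\bibitem{FL} S.~H.~Ferguson and M.~T.~Lacey. ``A characterization of product BMO
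by commutators.'' \emph{Acta Math.} \textbf{189} (2002); arXiv:math/0104144.

\bibitem{FS} S.~H.~Ferguson and C.~Sadosky. ``Characterizations of bounded mean
oscillation on the polydisk in terms of Hankel operators and Carleson measures.''
\emph{J. Anal. Math.} \textbf{81} (2000).

\bibitem{HTV} I.~Holmes, S.~Treil and A.~Volberg. ``Dyadic bi-parameter repeated
commutator and dyadic product BMO.'' arXiv:2101.00763.

\bibitem{J} S.~Janson. ``Characterizations of $H^1$ by singular integral
transforms on martingales and $R^n$.'' \emph{Math. Scand.} \textbf{41} (1977).

\bibitem{LPR} A.~Limani, K.-M.~Perfekt and E.~Rydhe. ``Carleson embeddings, weak
factorisation and Hankel forms in the bidisc.'' arXiv:2612.24626.

\bibitem{MLZ} T.~Ma, Y.~Lu and C.~Zu. ``Nehari's problem on the polydisc and the
Schatten class threshold for Helson forms.'' arXiv:2612.27073.

\bibitem{M} Y.~Meyer. \emph{Wavelets and Operators.} Cambridge University Press,
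1992.

\bibitem{N} Z.~Nehari. ``On bounded bilinear forms.'' \emph{Ann. of Math.}
\textbf{65} (1957).

\bibitem{SS} P.~Sj\"ogren and P.~Sj\"olin. ``Littlewood--Paley decompositions and
Fourier multipliers with singularities on certain sets.''
\emph{Ann. Inst. Fourier} \textbf{31} (1981).

\bibitem{U} A.~Uchiyama. ``A constructive proof of the Fefferman--Stein
decomposition of $BMO(\R^n)$.'' \emph{Acta Math.} \textbf{148} (1982).
\end{thebibliography}
\end{document}
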